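\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{{\mathbb{N}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Rounding Weighted Tables:\\ The Chung--Ross Conjecture for All Large $m$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Consider a table whose cells hold indivisible items of weight at most one. We want to split it into few tables in which every row and every column has weight at most one. Chung and Ross conjectured in 1991 that $2m-1$ tables suffice whenever each single row and column can be packed into $m$ unit bins. The best previous bound was $\lceil 2.2223\,m\rceil$.

We prove that $1.692\,m+O(1)$ tables suffice, whatever the dimensions of the table. Hence the conjecture holds for all sufficiently large $m$, and its factor two is not optimal. We also prove two bounds with optimal leading constants: $(2+o(1))W$ if all row and column weights are at most $W$, and $(1+o(1))m$ if every cell has weight $o(m)$.

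The main tool is a local, nearly unbiased version of bitwise matrix rounding that runs on a probability space of constant size.
\end{abstract}

\section{Introduction}

This paper is about splitting a table into parts under simultaneous constraints on its rows and columns. If the table counts identical units, matrix rounding solves this problem completely. We treat the case of indivisible items of different weights.

We view a table as a finite bipartite multigraph $G=(V,E)$. Rows and columns are vertices, and every item is an edge $e$ of weight $w_e\in(0,1]$. Let $E_u$ be the set of edges at $u$. The set $E_{uv}$ of edges joining $u$ and $v$ is called a \emph{cell}. For $F\subseteq E$, let $w(F)$ be its total weight and $\beta(F)$ the least number of unit bins into which it can be packed. A coloring of $E$ is \emph{feasible} if, at each vertex, the edges of each color have total weight at most one. Let $\chi(G)$ be the least number of colors in a feasible coloring, and put
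\[
 W:=\max_{u\in V} w(E_u),\qquad m:=\max_{u\in V}\beta(E_u).
\]
Clearly $W\le m\le\chi(G)$. Finally, let $a_1:=1$, $a_{i+1}:=a_i(a_i+1)$ and
\[
 h:=\sum_{i\ge1}\frac1{a_i}=1+\frac12+\frac16+\frac1{42}+\dots=1.6910\ldots
\]
Our main result is the following.

\begin{theorem}\label{tmain}
For every $\eps>0$ there is a constant $C$ such that every weighted bipartite multigraph satisfies
\[
 \chi(G)\le (h+\eps)\,m+C.
\]
In particular, there is an absolute constant $m_0$ such that $\chi(G)\le 2m-1$ whenever $m\ge m_0$.
\end{theorem}

\noindent
The second statement is the conjecture of Chung and Ross~\cite{CR} for all but finitely many values of $m$.

\subsection{Matrix Rounding and the Chung--Ross Conjecture}

By Baranyai's rounding lemma~\cite{Bar}, a real matrix can be rounded so that all row and column sums change by less than one. Let $X$ be a nonnegative integer matrix with row and column sums at most $m$. Rounding $X/m$, subtracting the result and repeating writes $X$ as a sum of $m$ partial permutation matrices. This is K\H{o}nig's edge coloring theorem, that is, $\chi(G)=m$ for unit weights. Doerr, Friedrich, Klein and Osbild~\cite{DFKO} showed how to compute such roundings quickly, without bias, and with errors below one in all initial intervals of rows and columns.

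The weighted problem comes from switching theory. In a three-stage Clos network, each input and each output switch has $m$ external links of unit capacity, and a call of bandwidth $w_e$ has to be routed through a single middle switch. The number of middle switches needed for a set of calls is $\chi(G)$. The Chung--Ross conjecture, in the form studied in~\cite{NV,KS}, states that $\chi(G)\le 2m-1$.

Du, Gao, Hwang and Kim~\cite{DGHK} proved the bound $41m/16+O(1)$. Correa and Goemans~\cite{CG} obtained $2.548\,W+o(W)$, Feige and Singh~\cite{FS} obtained $\lceil 2.25\,W\rceil$, and Khan and Singh~\cite{KS} obtained $\lceil 2.2223\,m\rceil$. To our knowledge, the last two are the best previous bounds that do not depend on the number of vertices. For multigraphs whose underlying graph is a tree, Sannyasi~\cite{San} proved $1.693\,m+12$. Ngo and Vu~\cite{NV} showed that $5m/4$ colors can be necessary.

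Two questions are left open by Theorem~\ref{tmain}. Our constant $m_0$ is very large, so we do not settle the conjecture for small $m$. We also do not determine the best factor in front of $m$, which now lies between $5/4$ and $h$.

\subsection{Asymptotically Optimal Bounds}

In terms of the row and column weights, we do obtain the best factor.

\begin{theorem}\label{tload}
For every $\eps>0$ there is a constant $C$ such that the following holds. If $j\in\N$ and all weights are at most $1/j$, then
\[
 \chi(G)\le\Big(1+\frac1j+\eps\Big)W+C.
\]
In particular, $\chi(G)\le(2+\eps)W+C$ for arbitrary weights.
\end{theorem}

\noindent
A single cell with many items of weight just above $1/(j+1)$ shows that the factor $1+1/j$ cannot be lowered. Thus, in the worst case, serving all rows and columns at once costs asymptotically no more than serving one of them.

If no single cell carries a noticeable share of the load, then even the trivial lower bound $m$ is nearly attained.

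\begin{theorem}\label{tsimple}
For every $\eps>0$ there are constants $\gamma>0$ and $C$ such that
\[
 \chi(G)\le(1+\eps)\,m+C
\]
whenever all cells have weight at most $\max\{1,\gamma m\}$. This includes all simple bipartite graphs.
\end{theorem}

\noindent
The three theorems follow from one statement. It says that the only real loss comes from packing the few heavy cells of each row and column separately.

\begin{theorem}\label{tgeneral}
For every $\eps>0$ there are constants $\gamma>0$ and $K_0$ such that the following holds for all real $K\ge K_0$. Call a cell \emph{heavy} if its weight exceeds $\gamma K$, and \emph{light} otherwise. Let $F_u$ be the union of the light cells at $u$. If
\begin{equation}\label{eq:hyp}
 \forall u\in V:\qquad \beta(F_u)+\sum_{v:\ E_{uv}\text{ heavy}}\beta(E_{uv})\ \le\ K,
\end{equation}
then $\chi(G)\le(1+\eps)K$.
\end{theorem}

\subsection{Algorithmic Applications}

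For fixed $\eps$, the colorings of Theorems~\ref{tmain} to~\ref{tsimple} can be computed in expected polynomial time. Since $m\le\chi(G)$, the asymptotic approximation ratio for weighted bipartite edge coloring drops from $2.2223$ to $1.692$. For simple bipartite graphs we get an asymptotic approximation scheme. This extends the scheme of Fernandez de la Vega and Lueker~\cite{VL} for bin packing, which is the case of a star.

\subsection{Related Rounding Methods}

Rounding results with an additive error are the usual tool for weighted items; see~\cite{CG,FS} for our problem and~\cite{BLRT} for recent work. Here they are not enough, since an error of a single item can already overfill a color. We therefore first split the instance into a bounded number of large pieces, called scenarios. Within a scenario, each vertex uses one bin pattern only. Additive errors then cost a few extra colors but never violate a capacity.

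The scenarios are the outcomes of a random experiment. Its core is the unbiased bitwise rounding of~\cite{DFKO}, which builds on the binary rounding method of Beck and Spencer~\cite{BS}. We make it local by cutting long alternating cycles, as is done in distributed matching algorithms~\cite{HKP,Fis}. Random matchings with nearly independent distant parts were used for edge coloring by Kahn~\cite{Kahn}.

We also use several standard devices: sorted blocks~\cite{MT,DGHK}, the Beck--Fiala argument~\cite{BF}, harmonic weights~\cite{BC,LL}, linear grouping~\cite{VL}, and a local lemma argument in the style of Harvey~\cite{Har}. We include proofs of the versions we need.

\section{Preliminaries}

This section contains two simple rounding lemmas and the reduction of our results to Theorem~\ref{tgeneral}. We write $[1..n]:=\{1,\dots,n\}$.

\begin{lemma}\label{lblocks}
Let $B\in\N$, and let each set $E_u$ be partitioned into parts. Then $E$ can be colored with $B$ colors such that, for each nonempty part $P$, each color contains at most $\lceil |P|/B\rceil$ edges of $P$, and these have total weight at most $\max_{e\in P}w_e+w(P)/B$.
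\end{lemma}

\begin{proof}
Sort each part by decreasing weight and cut it into blocks of $B$ consecutive edges, the last block being possibly shorter. Replace every vertex by its blocks. The resulting bipartite multigraph has maximum degree at most $B$. By K\H{o}nig's theorem it has a $B$-coloring in which no color occurs twice in a block. This gives the first bound. An edge outside the first block weighs at most the average of the preceding block, which gives the second.
\end{proof}

\noindent
At each vertex, fewer than $2W$ edges have weight above $1/2$, so $\lfloor 2W\rfloor$ colors suffice for all such edges. For the others, Lemma~\ref{lblocks} with $B=\lceil 2W\rceil$ and one part per vertex gives a feasible coloring. Hence
\begin{equation}\label{eq:crude}
 \chi(G)\le 4W+1 .
\end{equation}

\begin{lemma}\label{lbf}
Let $E$ and $Z$ be finite sets, and let $y(e,z)\ge0$ satisfy $\sum_{z\in Z}y(e,z)=1$ for all $e\in E$. Consider linear forms in these variables with coefficients in $[0,1]$, such that each variable occurs in at most two forms. Then $y$ can be rounded to a $0$--$1$ vector such that the sums $\sum_z y(e,z)$ are preserved, zero entries remain zero, and no form grows by more than $4$.
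\end{lemma}

\begin{proof}
Call a variable floating if it lies strictly between $0$ and $1$. Call a form protected if its coefficients on floating variables add up to more than $4$. Suppose that $n>0$ variables are floating. Then at most $n/2$ of the sums contain a floating variable, and fewer than $2n/4$ forms are protected. So we can move the floating variables along a line, keeping the sums and the protected forms constant, until one more variable is integral. We repeat this until no variable is floating. A form can change only after it has lost its protection, and then by at most $4$.
\end{proof}

\noindent
For $F\subseteq E$ define the \emph{harmonic weight} $\varphi(F):=\sum_{e\in F}1/\lfloor 1/w_e\rfloor$. Note that $\varphi$ is additive and that $\varphi(F)\ge w(F)$.

\begin{lemma}\label{lharm}
Let $F\subseteq E$.
\begin{enumerate}
\item[(a)] If $j\in\N$ and all weights in $F$ are at most $1/j$, then $\varphi(F)\le(1+1/j)\,w(F)$.
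\item[(b)] $\varphi(F)\le h\,\beta(F)$.
\item[(c)] $\beta(F)\le\frac r{r-1}\varphi(F)+r$ for every integer $r\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $i=\lfloor 1/w_e\rfloor$, then $i\ge j$ and $1/i<(1+1/i)\,w_e$.

(b) We show by induction on $|F|$, for all $i$ at once, that $w(F)\le1/a_i$ implies $\varphi(F)\le\sum_{j\ge i}1/a_j$. Applying the case $i=1$ to each bin then proves the claim. If some edge has weight above $1/(a_i+1)$, then it contributes $1/a_i$. The other edges weigh at most $1/a_i-1/(a_i+1)=1/a_{i+1}$ in total, and we use induction. If there is no such edge, then (a) gives $\varphi(F)\le 1/a_i+1/a_{i+1}$.

(c) For each $j<r$, pack the edges with $\lfloor 1/w_e\rfloor=j$ in groups of $j$. Pack the remaining edges in any order, opening a new bin only when the next edge does not fit. In each of these $r$ classes, all bins but one have harmonic weight at least $1-1/r$.
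\end{proof}

\begin{proof}[Proof of Theorems~\ref{tmain} to~\ref{tsimple} from Theorem~\ref{tgeneral}]
Take $\gamma$ and $K_0$ for some $\eps'>0$. Let $r\ge2$, let $\Phi:=\max_u\varphi(E_u)$, and put
\[
 K:=\tfrac r{r-1}\,\Phi+r\,(1/\gamma+1)+K_0 .
\]
Since $w(E_u)\le K$, there are at most $1/\gamma$ heavy cells at $u$. Applying Lemma~\ref{lharm}(c) to each of them and to $F_u$ verifies~\eqref{eq:hyp}. Thus $\chi(G)\le(1+\eps')K$. For small $\eps'$ and large $r$, Theorem~\ref{tmain} now follows from Lemma~\ref{lharm}(b), and Theorem~\ref{tload} from Lemma~\ref{lharm}(a).

For Theorem~\ref{tsimple}, take $\eps'=\eps$ and $K:=\max\{m,K_0,1/\gamma\}$. Then no cell is heavy, and~\eqref{eq:hyp} holds by the definition of $m$.
\end{proof}

\section{Local Bitwise Rounding}

We now provide the random experiment. It will have two properties that ordinary unbiased rounding lacks: the outcome at a vertex depends on a bounded neighborhood only, and the total number of outcomes is bounded.

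\subsection{Rounding with Short Cycles}

Let $t=2^\ell$ with $\ell\in\N$, and let $H$ be a bipartite multigraph of maximum degree at most $t$. Giving each edge the value $1/t$ yields a fractional matching, which we round in $\ell$ steps.

\begin{lemma}\label{llocal}
There are an integer $R$ and a finite set $S$, both depending only on $t$, such that for each such $H$ there is a rule with the following properties. For every assignment of seeds from $S$ to the vertices, the rule outputs a matching $Y$ of $H$. Moreover,
\begin{enumerate}
\item[(a)] which edges at a vertex $u$ belong to $Y$ depends only on the seeds of the vertices within distance $R$ of $u$;
\item[(b)] if these seeds are independent and uniform, then each edge $f$ at $u$ satisfies
\[
 \Big(1-\frac1t\Big)\frac1t\ \le\ \Pr(f\in Y)\ \le\ \frac1t .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an order of the edges. Let $\xi:=1/(2\ell t)$, and choose an even $L$ with $2(1-\xi)^{L/2}\le\xi$. In each of the $\ell$ steps, each edge has a fair coin, and it is \emph{marked} with probability $\xi$. This random data is stored in the seed of the endpoint of the edge that is a row. A uniform element of a suitable finite set $S$ provides independent data for $t$ edges.

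In one step we do the following with the edges that are still present. At each vertex we pair the first edge with the second, the third with the fourth, and so on. Consider the auxiliary multigraph whose nodes are the edges and whose links are the pairs. Each node is in at most one row pair and at most one column pair, so the components are paths and even cycles. Delete the marked nodes, and then delete all components with more than $L$ nodes. Each remaining component has two alternating classes, one of which is empty if the component is a single node. Keep one of the two classes, as decided by the coin of the first edge of the component.

At most one edge of each pair survives. Hence a degree $d$ becomes at most $\lceil d/2\rceil$, and after $\ell$ steps we have a matching.

To decide the fate of an edge in one step, it suffices to follow at most $L$ links in both directions. This involves only edges within distance $L+1$ in the line graph of $H$. Thus (a) holds with $R:=\ell(L+1)+1$.

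By (a), we may assume in (b) that all seeds are independent and uniform. Condition on the earlier steps, and let $f$ be present. If $f$ lies in a component with more than $L$ nodes after the marked nodes have been deleted, then in one of the two directions the next $L/2$ nodes are distinct and unmarked. So $f$ is deleted with probability at most $\xi+2(1-\xi)^{L/2}\le2\xi$. Otherwise it is kept with probability exactly $1/2$. Hence $\Pr(f\in Y)$ lies between $2^{-\ell}(1-2\xi)^\ell\ge(1-1/t)/t$ and $2^{-\ell}=1/t$.
\end{proof}

\subsection{Sharing Seeds}

To bound the size of the probability space, we give labels to the vertices and let all vertices with the same label share a seed. The next lemma is used to choose the labels. Its constants do not depend on the number of nonzero entries in a row, which matters because tiny edges allow unbounded degrees.

\begin{lemma}\label{lspread}
For every $\theta>0$ there are $\gamma>0$ and $\Lambda\in\N$ with the following property. Let $A$ be a matrix with entries in $[0,\gamma]$ and with all row and column sums at most one. Then its columns can be split into $\Lambda$ classes such that each row has sum at most $\theta$ on each class.
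\end{lemma}

\begin{proof}
Let $\Lambda:=\lceil3/\theta\rceil$ and $\kappa:=1/\Lambda$. Choose $i_0$ so large that
\[
 2^{3-i_0}\le\kappa^2,\qquad \sum_{i\ge i_0}2^{-i/2}\le\kappa,\qquad
 \Lambda\exp(-4\kappa2^{i/2})\le4^{-i}\ \text{ for all }i\ge i_0,
\]
and put $\gamma:=2^{-i_0}$. Assign the columns to classes independently and uniformly.

For a row $u$ and $i\ge i_0$, let $X_{ui}$ be the set of columns $x$ with $2^{-i-1}<A_{ux}\le2^{-i}$, and let $\alpha$ be the sum of these entries. We ignore empty sets $X_{ui}$. Let $\mathcal B_{ui}$ be the event that some class receives more than $2\kappa\alpha+2^{-i/2}$ of this sum. The squares of the entries add up to at most $2^{-i}\alpha$, and $2^{i+1}\alpha\ge|X_{ui}|$. Thus Hoeffding's inequality gives
\begin{align*}
 \Pr(\mathcal B_{ui})&\le\Lambda\exp\Big(-\frac{2(\kappa\alpha+2^{-i/2})^2}{2^{-i}\alpha}\Big)\\
 &\le\Lambda\exp\big(-\kappa^2|X_{ui}|-4\kappa2^{i/2}\big)\ \le\ 4^{-i}\exp(-\kappa^2|X_{ui}|).
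\end{align*}
We apply the general Lov\'asz local lemma, giving $\mathcal B_{ui}$ the weight $4^{-i}$. For each $j$, a column belongs to at most $2^{j+1}$ of the sets $X_{vj}$. So the product of the factors $1-4^{-j}$ over all events $\mathcal B_{vj}$ that share a column with $\mathcal B_{ui}$ is at least
\[
 \exp\Big(-2|X_{ui}|\sum_{j\ge i_0}2^{j+1}4^{-j}\Big)=\exp\big(-2^{3-i_0}|X_{ui}|\big)\ge\exp(-\kappa^2|X_{ui}|).
\]
Hence the condition of the local lemma holds, and some assignment avoids all the events. Summing over $i$, each row then has sum at most $2\kappa+\kappa\le\theta$ on each class.
\end{proof}

\noindent
Let $V$ be the vertex set of $H$, and let $N(u)$ be the set of vertices within distance $R$ of $u$ in $H$. Given a labeling of $V$, we call $v$ and $v'$ \emph{linked} if some label occurs both in $N(v)$ and in $N(v')$. In particular, every vertex is linked to itself.

\begin{lemma}\label{llabels}
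For all $t$ and $\eta>0$ there are $\gamma>0$ and $\Lambda'\in\N$ such that the following holds for every $H$ as above. Let $g\colon V\times V\to[0,\gamma]$ be symmetric with row sums at most one. Then there is a labeling $V\to[1..\Lambda']$ that is injective on each $N(u)$ and satisfies
\begin{equation}\label{eq:linked}
 \forall u,v'\in V:\qquad\sum_{v\text{ linked to }v'}g(u,v)\le\eta .
\end{equation}
\end{lemma}

\begin{proof}
We have $|N(u)|\le D:=t^{R+1}$, and $x\in N(v)$ is equivalent to $v\in N(x)$. Hence the matrix
\[
 A_{ux}:=\frac1D\sum_{v\in N(x)}g(u,v)
\]
has entries at most $\gamma$ and row and column sums at most one. Apply Lemma~\ref{lspread} with $\theta:=\eta/D^2$. Each vertex lies in a common set $N(u)$ with fewer than $D^2$ others. So we can greedily refine the $\Lambda$ classes to $\Lambda':=\Lambda D^2$ labels such that the labeling is injective on each $N(u)$.

For a fixed label, the sum of $g(u,v)$ over all $v$ for which this label occurs in $N(v)$ is at most $D\theta$. At most $D$ labels occur in $N(v')$, which proves~\eqref{eq:linked}.
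\end{proof}

\section{Rounding Weighted Tables}

In this section we prove Theorem~\ref{tgeneral}. The constants are chosen in the following order. Let $t\ge16$ be a power of two such that $\delta:=1/t\le\eps/22$. Put
\[
 M:=t^{t^2},\qquad b:=4tM,\qquad \eta:=\frac{\delta^4}{2b^4}.
\]
Take $R$ and $S$ from Lemma~\ref{llocal}, and take $\gamma$ and $\Lambda'$ from Lemma~\ref{llabels}. Decreasing $\gamma$ if necessary, we assume $\gamma\le\delta$. All of these depend on $\eps$ only. Finally, $K_0$ is chosen sufficiently large in terms of them.

Let $G$ and $K\ge K_0$ satisfy~\eqref{eq:hyp}. Then $w(E_u)\le K$, so each vertex has at most $1/\gamma$ heavy cells. We use the two integers
\[
 s:=\lfloor\delta K/M\rfloor\ge\frac{\delta K}{2M}=\frac{2K}{b},\qquad
 \mu:=\lfloor\delta\gamma K\rfloor\ge\frac{\delta\gamma K}2 .
\]

\subsection{Light Cells}

At each vertex, we arrange the edges of the light cells according to a bounded number of bin patterns.

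\begin{definition}
A \emph{port} at $u$ is a set $P\subseteq F_u$ with a \emph{capacity} $c_P\in(0,1]$. It is of one of two kinds.
\begin{enumerate}
\item[(a)] In a \emph{large} port, all weights lie in $(\delta,c_P]$, and each edge has \emph{size} $\sigma_P(e):=1$.
\item[(b)] In a \emph{small} port, all weights are at most $\delta$, we have $c_P\ge2\delta$, and each edge has size $\sigma_P(e):=w_e/(c_P-\delta)$.
\end{enumerate}
A \emph{batch} is a set of ports at $u$ whose capacities add up to at most one.
\end{definition}

\noindent
For both kinds of ports we have
\begin{equation}\label{eq:size}
 \sigma_P(e)\le\min\{1,\,t\,w_e\}.
\end{equation}

\begin{lemma}\label{lports}
Each $F_u$ can be partitioned into ports of total size at most $s$ each, and these can be partitioned into $b_u$ batches, such that
\[
 b_u\,s\le\beta(F_u)+7\delta K .
\]
In particular, $b_u\le 2K/s\le b$.
\end{lemma}

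\begin{proof}
Start from a packing of $F_u$ into $\beta(F_u)\le K$ bins. Call an edge large if its weight exceeds $\delta$, and small otherwise. Sort the large edges by decreasing weight and cut them into classes of $q:=\lceil\delta K\rceil$ consecutive edges, the last class being possibly smaller. There are at most $t^2$ classes. The \emph{rounded weight} of a large edge is the largest weight in its class.

Remove all large edges from the bins. Give each edge of the first class a new bin. For $i>q$, put the $i$-th edge where the $(i-q)$-th edge was. Then no bin is overfull, even with the rounded weights.

For a bin, let $\rho$ be one minus the rounded weight of its large edges. If $\rho<2\delta$, remove all its small edges. Otherwise remove small edges one at a time until the remaining ones weigh at most $\rho-\delta$. This removes weight at most $2\delta$ from each original bin. Pack the removed edges greedily into new bins, each filled to at most $1-\delta$. These bins have $\rho=1$, and all but one of them are at least half full. The total number of bins is now at most
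\[
 \beta(F_u)+(\delta K+1)+(4\delta K+1).
\]

The \emph{pattern} of a bin is the multiset of the classes of its large edges. It determines $\rho$. A bin has fewer than $t$ large edges, so there are at most $M$ patterns. Split the bins of each pattern into as few groups of at most $s$ bins as possible.

Each group yields one batch, as follows. For each element of the pattern, counted with multiplicity, form a large port that takes one edge of this class from each bin of the group. Its capacity is the rounded weight of the class. If the group has small edges, they form one small port of capacity $\rho$. Every port has total size at most $s$, and the capacities add up to at most one. Finally,
\[
 b_u\,s\le\beta(F_u)+5\delta K+2+Ms\le\beta(F_u)+7\delta K.\qedhere
\]
\end{proof}

\subsection{Heavy Cells}

Pack each heavy cell $E_{uv}$ into $\beta(E_{uv})$ bins, and replace the content of each bin by a single edge of the same total weight. We call these edges \emph{bundles}. It suffices to color the modified multigraph, whose edges are the bundles and the edges of the light cells.

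Split the bundles of each heavy cell into as few \emph{packets} of at most $\mu$ bundles as possible. Let $H$ be the bipartite multigraph on $V$ that has one edge for each packet. If $n_u$ denotes the number of bundles at $u$, then
\[
 \mu\deg_H(u)\le n_u+\mu/\gamma\le n_u+\delta K .
\]
Put
\[
 J:=\Big\lceil\frac{(1+10\delta)K}{\mu t}\Big\rceil,\qquad k:=J\mu t .
\]
Since $\gamma K/2\le\mu t\le\gamma K\le\delta K$, we have
\begin{equation}\label{eq:k}
 (1+10\delta)K\le k\le(1+11\delta)K\le 2K\le bs,\qquad J\le4/\gamma .
\end{equation}
By the first bound of Lemma~\ref{lblocks}, we can split the edges of $H$ into multigraphs $H_1,\dots,H_J$ on $V$ with $\deg_{H_i}(u)\le\deg_H(u)/J+1$. Condition~\eqref{eq:hyp} says that $n_u+\beta(F_u)\le K$. Together with Lemma~\ref{lports}, this yields
\begin{equation}\label{eq:budget}
 \frac{\deg_{H_i}(u)}t+\frac{b_us}k\ \le\ \frac{n_u+\beta(F_u)+8\delta K}k+\delta\ \le\ \frac{1+8\delta}{1+10\delta}+\delta\ \le\ 1,
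\end{equation}
where the last step uses $\delta\le1/10$. In particular, each $H_i$ has maximum degree at most $t$.

\subsection{A Nearly Unbiased Assignment}

Fix $i\in[1..J]$. Let $g(u,v):=w(E_{uv})/K$ if $E_{uv}$ is a light cell, and $g(u,v):=0$ otherwise. Label the vertices by applying Lemma~\ref{llabels} to $H_i$ and $g$. Let
\[
 \Omega:=\big(S\times[1..b!]\big)^{\Lambda'}
\]
carry the uniform distribution. An outcome $\omega\in\Omega$ gives a seed and a number to each label, and hence to each vertex.

From the seeds, Lemma~\ref{llocal} computes a matching $Y$ of $H_i$. We call the packets in $Y$ \emph{active}. Each vertex $u$ that is not covered by $Y$ and has $b_u\ge1$ selects one of its batches, using its number modulo $b_u$. We call the ports of this batch active. For every $\omega$, the active objects at a vertex are therefore a single packet, the ports of a single batch, or nothing.

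For a port $P$, let $I_P$ be the indicator that $P$ is active, and let $p_P:=\Pr(I_P=1)$. The labeling is injective on each $N(u)$, so Lemma~\ref{llocal}(b) applies. Moreover, the choice of the batch is uniform and independent of the seeds. For a port $P$ at $u$, we get from~\eqref{eq:budget} and~\eqref{eq:k} that
\begin{equation}\label{eq:p}
 p_P\ \ge\ \frac1{b_u}\Big(1-\frac{\deg_{H_i}(u)}t\Big)\ \ge\ \frac sk\ \ge\ \frac1b .
\end{equation}
The variable $I_P$ depends only on the coordinates of $\omega$ whose labels occur in $N(u)$. Hence two ports at vertices that are not linked are active independently.

Each edge $e$ of a light cell lies in two ports, one at either end. Given a port $P$ and $e\in P$, let $Q(e)$ be the other port. Define
\[
 Z_P:=\sum_{e\in P}\sigma_P(e)\,\frac{I_{Q(e)}}{p_{Q(e)}},
\]
and call $P$ \emph{overloaded} if $Z_P>(1+\delta)s$.

\begin{lemma}\label{lover}
Each port is overloaded with probability at most $\delta/(2b^2)$.
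\end{lemma}

\begin{proof}
Let $P$ be a port at $u$. The mean of $Z_P$ is the total size of $P$, which is at most $s$. Let $e,e'\in P$ have other endpoints $v$ and $v'$. The covariance of $I_{Q(e)}/p_{Q(e)}$ and $I_{Q(e')}/p_{Q(e')}$ is zero unless $v$ and $v'$ are linked. In any case it is at most $1/p_{Q(e)}\le b$.

For fixed $e'$, the edges $e\in P$ for which $v$ is linked to $v'$ have total weight at most $\eta K$ by~\eqref{eq:linked}. By~\eqref{eq:size}, their total size is at most $t\eta K$. Since $K\le bs$, we obtain
\[
 \Var(Z_P)\le b\cdot s\cdot t\eta K\le b^2t\eta s^2 .
\]
By Chebyshev's inequality, the probability in question is at most $b^2t^3\eta=\delta/(2b^2)$.
\end{proof}

\noindent
We carry out this construction for every $i$. A \emph{scenario} is a pair $z=(i,\omega)\in[1..J]\times\Omega$. By~\eqref{eq:k}, the number $T:=J|\Omega|$ of scenarios is bounded in terms of $\eps$ alone.

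We now distribute the edges fractionally over the scenarios. For a bundle $e$, let $y(e,z):=t/|\Omega|$ if its packet belongs to $H_i$ and is active in $z$, and let $y(e,z):=0$ otherwise. For an edge $e$ of a light cell $E_{uv}$ with ports $P$ and $Q$, let
\[
 y(e,z):=\frac1T\cdot\frac{I_P\,I_Q}{p_P\,p_Q}
\]
if $u$ and $v$ are not linked and neither port is overloaded, and let $y(e,z):=0$ otherwise. Here links and probabilities refer to $i$, and the random variables are evaluated at $\omega$. We add one more option $\bot$, which stands for rejection, and put $y(e,\bot):=1-\sum_z y(e,z)$, the sum being over all scenarios.

\begin{lemma}\label{lfrac}
The assignment $y$ has the following properties.
\begin{enumerate}
\item[(a)] We have $y(e,\bot)\ge0$ for all edges, and $\sum_{e\in E_u}w_e\,y(e,\bot)\le2\delta K$ for all vertices $u$.
\item[(b)] For each scenario $z$, each packet $f$ and each port $P$,
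\[
 \sum_{e\in f}y(e,z)\le\frac kT,\qquad\sum_{e\in P}\sigma_P(e)\,y(e,z)\le(1+\delta)\frac kT .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For a bundle $e$ in the packet $f$, we have $\sum_zy(e,z)=t\Pr(f\in Y)$. By Lemma~\ref{llocal}, this lies in $[1-\delta,1]$.

Now let $e$ lie in a light cell $E_{uv}$, and fix an index $i$ for which $u$ and $v$ are not linked. Then $I_PI_Q/(p_Pp_Q)$ has mean one, and it is at most $b^2$ by~\eqref{eq:p}. By Lemma~\ref{lover}, setting it to zero whenever $P$ or $Q$ is overloaded lowers the mean by at most $\delta$. Hence
\[
 \frac{1-\delta}J\le\sum_{\omega\in\Omega}y(e,(i,\omega))\le\frac1J .
\]
So $y(e,\bot)$ is nonnegative, and it is at most $\delta$ plus the fraction of indices $i$ for which $u$ and $v$ are linked. For each $i$, the light cells between $u$ and the vertices linked to $u$ weigh at most $\eta K$ in total, by~\eqref{eq:linked} with $v'=u$. Therefore the sum in (a) is at most $\delta\,w(E_u)+\eta K\le2\delta K$.

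(b) For a packet, the sum is at most $\mu t/|\Omega|=k/T$. For an overloaded port it is zero. For any other port, \eqref{eq:p} shows that it is at most
\[
 \frac{Z_P}{T\,p_P}\le\frac{(1+\delta)s}{T}\cdot\frac ks .\qedhere
\]
\end{proof}

\subsection{Final Result}

\begin{proof}[Proof of Theorem~\ref{tgeneral}]
Apply Lemma~\ref{lbf} to $y$, using the sums bounded in Lemma~\ref{lfrac} as linear forms. Their coefficients lie in $[0,1]$. A variable $y(e,z)$ occurs in the form of one packet or in the forms of two ports, and a variable $y(e,\bot)$ occurs in the forms of the two endpoints of $e$. So the lemma applies, and every edge is either assigned to one scenario or rejected.

Consider the edges assigned to a scenario $z$, and let
\[
 B:=\lceil(1+\delta)k/T\rceil+4 .
\]
Zero entries of $y$ remain zero. Hence, at each vertex, these edges all belong to one packet, or they all belong to the ports of one batch. A packet contributes at most $B$ of them, and a port contributes edges of total size at most $B$.

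Color these edges with $B$ colors by Lemma~\ref{lblocks}, where the parts are given by the packets and the ports. Each color receives at most one edge from each packet and at most one from each large port. From a small port $P$ it receives weight at most
\[
 \delta+\frac{B\,(c_P-\delta)}B=c_P .
\]
Thus no color receives more than the capacity of any port. Since bundles weigh at most one and the capacities in a batch add up to at most one, the coloring is feasible.

We use different colors for different scenarios. The rejected edges have weight at most $2\delta K+4$ at each vertex, so by~\eqref{eq:crude} they need at most $8\delta K+17$ further colors. With~\eqref{eq:k} we arrive at
\begin{align*}
 \chi(G)&\le TB+8\delta K+17\ \le\ (1+\delta)(1+11\delta)K+8\delta K+5T+17\\
 &\le(1+21\delta)K+5T+17 .
\end{align*}
As $T$ is bounded in terms of $\eps$, this is at most $(1+22\delta)K\le(1+\eps)K$ if $K_0$ is large enough.
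\end{proof}

\noindent
It remains to justify the claim on the running time. The proof works for any given packings of the sets $F_u$ and of the heavy cells whose numbers of bins satisfy~\eqref{eq:hyp}; they need not be optimal. For Theorems~\ref{tmain} and~\ref{tload}, the packings are those in the proof of Lemma~\ref{lharm}(c). For Theorem~\ref{tsimple}, we pack each $E_u$ by the scheme of~\cite{VL} and replace $m$ in the definition of $K$ by the largest number of bins used. The classes in Lemma~\ref{lspread} are found in expected polynomial time by the algorithm of Moser and Tardos~\cite{MoT}. The scenarios can be enumerated, since their number is bounded. All other steps consist of sorting, linear algebra and edge coloring of bipartite multigraphs.

\end{document}
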